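\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[height=22.5cm,width=15.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{ex}{Example}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}

\title{Discrete series and the fibers of the moment map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X=G/H$ be a unimodular algebraic homogeneous space of a connected real-reductive group. We show that the representation attached to an elliptic orbit occurs in $L^2(X)$ with multiplicity equal to the Riemann--Roch number of the corresponding reduced space of $T^*X$, provided that the parameter is large and its direction stays away from finitely many walls. No properness is assumed. If a minimal parabolic subgroup has an open orbit in $X$, this determines the discrete series of $X$, with multiplicities, outside a set of parameters of density zero.
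\end{abstract}

\maketitle

\section{Introduction}

Let $G=K\exp(\lie p)$ be a connected real-reductive group and let $H$ be an algebraic subgroup such that $X=G/H$ carries an invariant measure. Let $\mu\colon T^*X\to\lie g^*\cong\lie g$ be the moment map. The orbit method predicts that the decomposition of $L^2(X)$ can be read off from the reduced spaces
\[
X_\lambda:=\mu^{-1}(\lambda)/G_\lambda\cong\bigl(\Ad(G)\lambda\cap\lie h^\perp\bigr)/H .
\]

For Hamiltonian actions of compact groups on compact manifolds this principle is well understood. Multiplicities are Riemann--Roch numbers of reduced spaces (\cite{GS}, \cite{Me}), and in the K\"ahler case the moment map separates the orbits exactly for spherical manifolds (\cite{Bri}). Miebach and St\"otzel (\cite{MS}) extended the second statement to real-reductive groups: a minimal parabolic subgroup has an open orbit if and only if the gradient map almost separates the $K$--orbits. They also observed that such \emph{real spherical} spaces need not be multiplicity-free. Their multiplicities are now known to be finite (\cite{KO}), and the question is whether moment geometry still computes them.

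We study this question for the \emph{discrete series}, i.\,e.\ for the irreducible subrepresentations of $L^2(X)$. These are classified for symmetric spaces (\cite{FJ}, \cite{OM}), and further families are constructed in \cite{Ko}. For real spherical spaces their infinitesimal characters lie in a lattice (\cite{KKOS}), but an explicit parametrization is described there as out of reach. Infinitely many exist if $\lie h^\perp$ contains an open set of elliptic elements (\cite{DKKS}, \cite{HO}). The closest earlier result is due to Harris and Oshima (\cite{HO}), who determine the asymptotic cone of the support of $L^2(X)$. This does not decide whether a given representation occurs, or how often.

The complexified image of $\mu$ meets a Cartan subalgebra in a finite union $\mathcal S$ of subspaces. We remove finitely many smaller subspaces, the \emph{walls}, and call the remaining points \emph{generic} (Definition~\ref{def:generic}). Let $\lie t_K$ be a Cartan subalgebra of $\lie k$. For generic $\lambda\in\lie t_K$ the space $X_\lambda$ is a symplectic orbifold, possibly empty. If $\lambda$ is large and \emph{admissible}, which is an integrality condition, then cohomological induction attaches to it an irreducible unitary representation $\pi_\lambda$. The highest weight $\Lambda$ of its lowest $K$--type defines a line bundle on $X_\lambda$, and we write $Q(X_\lambda)$ for the Riemann--Roch number of this bundle. A non-compact component counts as $\infty$ unless the bundle has no non-zero smooth section on it (Definition~\ref{def:Q}).

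\begin{mainthm}\label{thm:main}
Let $\Gamma\subset\lie t_K$ be a closed cone whose non-zero elements are generic. For all but finitely many admissible $\lambda\in\Gamma$ we have
\[
\dim\Hom_G\bigl(\pi_\lambda,L^2(X)\bigr)=Q(X_\lambda).
\]
\end{mainthm}

Here $H$ need not be reductive or spherical, and neither $\mu$ nor the action is assumed to be proper. For real spherical spaces we obtain a classification. We write $\rho_\lambda$ for a half sum of positive roots of the centralizer of $\lambda$.

\begin{mainthm}\label{thm:spherical}
Suppose that a minimal parabolic subgroup of $G$ has an open orbit in $X$.
\begin{enumerate}
\item For every generic $\lambda\in\lie t_K$ the orbifold $X_\lambda$ is compact.
\item Let $\Gamma\subset\mathcal S$ be a closed cone, stable under the Weyl group $W$, whose non-zero elements are generic. For large $\lambda\in\Gamma$ the discrete series of $X$ with infinitesimal character $\lambda+\rho_\lambda$ consists of the $\pi_{\lambda'}$ with $\lambda'\in W\lambda\cap\lie t_K$ admissible, each with multiplicity $Q(X_{\lambda'})\ge0$.
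\item If a Borel subgroup of $G^\C$ has an open orbit in $G^\C/H^\C$, then $X_\lambda$ is finite, and $Q(X_\lambda)$ is the number of $H$--orbits $\Ad(Hg^{-1})\lambda\subset\lie h^\perp$ for which the character $e^\Lambda$ is trivial on $K_\lambda\cap gHg^{-1}$.
\end{enumerate}
\end{mainthm}

The proof is a quantized form of the shifting technique. Instead of the minima of $|\mu-\lambda|^2$ we study the bottom of the spectrum of the corresponding operator on $L^2(X)$, and we count the low-lying states in two ways. Representation theory shows that each of them generates a copy of $\pi_\lambda$. On the other hand, they concentrate along the fiber $\mu^{-1}(\lambda)$, viewed as a submanifold of $X$, where the operator is close to a harmonic oscillator plus a Dolbeault Laplacian. The isotropy algebras of $X$ vary in a compact family, and this makes all estimates uniform although $X$ is not compact.

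Several ideas are borrowed. Analytic localization is the method of Tian and Zhang (\cite{TZ}) for compact groups, and vectors concentrated at a point of a coadjoint orbit are central in \cite{NV}. Lemma~\ref{lem:rigid} uses Parthasarathy's inequality and Vogan's argument on lowest $K$--types (\cite{Vo}). The compact case of Proposition~\ref{prop:landau} follows \cite{GU} and \cite{MM}.

We prove nothing about small parameters or parameters near the walls. It would be interesting to know whether the formula holds there too, and whether it extends to the continuous spectrum.

\section{The moment map of a homogeneous space}

In this section we fix the notation, recall what is known about the image of $\mu$, and define generic elements.

\subsection{The image of the moment map}

Let $G$ be the identity component of the group of real points of a connected reductive group $G^\C$, with Cartan involution $\theta$. Let $H$ be an open subgroup of $G\cap H^\C$, where $H^\C$ is an algebraic subgroup defined over $\mathbb R$. We choose a $G$-- and $\theta$--invariant symmetric bilinear form $\ip{\cdot,\cdot}$ on $\lie g$ which is positive definite on $\lie k$ and negative definite on $\lie p$. The symbol $\perp$ refers to this form. Norms and orthonormal bases refer to $|A|^2=\ip{A,\theta A}$. If $\lie h_x$ is the isotropy algebra of $x\in X$, then $T^*X=\{(x,\eta);\ \eta\in\lie h_x^\perp\}$ and $\mu(x,\eta)=\eta$.

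The centralizer $\lie j$ of $\lie t_K$ is a Cartan subalgebra of $\lie g$. Let $W$ be the Weyl group of $\lie j^\C$ in $\lie g^\C$. We identify $\lambda\in\lie j^\C$ with the functional $i\ip{\lambda,\cdot}$. Weights of $K$ are then elements of $\lie t_K$, and an infinitesimal character is real if it lies in $\lie t_K+i(\lie j\cap\lie p)$.

Let $Z\subset\lie g^\C$ be the closure of $\Ad(G^\C)(\lie h^\perp)^\C$. The first assertion below is due to Knop (\cite{Kn2}).

\begin{thm}[{\cite[Theorems~1.2 and~1.5]{HO}}]\label{thm:HO}
There is a subspace $\lie s\subset\lie j^\C$ such that $Z$ is the closure of $\Ad(G^\C)\lie s$. Let $\lie l_{\lie s}$ be its centralizer and let $\rho_{\lie s}$ be a half sum of positive roots of $\lie l_{\lie s}$. There is a constant $d_0$ such that every $\pi$ in the support of $L^2(X)$ has the following properties.
\begin{enumerate}
\item Its infinitesimal character has a representative $\chi\in\lie s+\rho_{\lie s}$.
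\item Suppose that $|\ip{\chi,\alpha}|\ge d_0$ for all such $\chi$ and all roots $\alpha$ outside $\lie l_{\lie s}$. Then $\pi$ is obtained by cohomological and parabolic induction from a semisimple orbit $\Ad(G)\lambda'$ with $\lie g^\C_{\lambda'}$ conjugate to $\lie l_{\lie s}$, and its infinitesimal character is $\lambda'+\rho_{\lambda'}$.
\end{enumerate}
\end{thm}

We set $\mathcal S:=Z\cap\lie j^\C=\bigcup_{w\in W}w\lie s$.

\subsection{Limits of isotropy algebras}

Let $\mathcal X$ be the closure of $\{\lie h_x;\ x\in X\}$ in the Grassmannian of $\lie g$. It is compact and semialgebraic, and $\lie h'^\perp\subset Z$ for all $\lie h'\in\mathcal X$.

\begin{lem}\label{lem:small}
\begin{enumerate}
\item There is $r_0>0$ such that, for all $x\in X$ and $A\in\lie g$ with $|A|<r_0$, the equation $\exp(A)x=x$ implies $A\in\lie h_x$.
\item There are only finitely many subspaces $\lie t_K\cap\lie h'$ with $\lie h'\in\mathcal X$.
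\end{enumerate}
\end{lem}

\begin{proof}
By Chevalley's theorem $H^\C$ is the stabilizer of a line $\ell$ in a representation of $G^\C$. If $\exp(A)$ fixes $gH$, then it stabilizes $g\ell$. For small $A$ the logarithmic series shows that $A$ stabilizes $g\ell$ as well. This proves (1).

Let $\lie h'=\lim\lie h_{x_n}$. The limits of the convergent sequences $g_n\in G_{x_n}$ form a closed subgroup of $G$, and by (1) its Lie algebra is $\lie h'$. Hence $\lie t_K\cap\lie h'$ is the Lie algebra of a torus. The subspaces in (2) therefore form a countable semialgebraic set, which must be finite.
\end{proof}

By (1), the map $A\mapsto\exp(A)x$ is a chart on a ball of fixed radius in the Euclidean orthogonal complement of $\lie h_x$. In this chart the vector fields $A_X$, the map $x'\mapsto\lie h_{x'}$ and, up to a constant factor, the invariant measure are given by smooth expressions which depend only on $\lie h_x\in\mathcal X$. We call an object \emph{uniformly smooth} if its derivatives in these charts are bounded independently of $x$.

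\subsection{Generic elements}

\begin{defn}\label{def:generic}
Let $\lie s'$ be a $W$--translate of $\lie s$. A \emph{wall} is a proper subspace of $\lie s'$ of one of the following forms:
\begin{enumerate}
\item the intersection of $\lie s'$ with another translate of $\lie s$,
\item the fixed point set in $\lie s'$ of $\theta$ or of an element of $W$,
\item $\lie s'\cap(\lie s'\cap\lie t_K\cap\lie h')^\perp$ with $\lie h'\in\mathcal X$.
\end{enumerate}
A point of $\mathcal S$ is \emph{generic} if it lies on no wall.
\end{defn}

By Lemma~\ref{lem:small} there are finitely many walls. Let $\xi_0\in\lie t_K$ be generic. The unique translate of $\lie s$ through $\xi_0$ is fixed pointwise by $\theta$ and is stable under complex conjugation. It therefore equals $\lie t^\C$ for a subspace $\lie t\subset\lie t_K$. The connected group $L:=G_{\xi_0}$ is the centralizer of $\lie t$. We put
\[
K_L:=K\cap L,\qquad\lie l_0:=\lie l\cap\lie t^\perp,\qquad\lie m:=\lie l^\perp,
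\]
so that $\lie g=\lie t\oplus\lie l_0\oplus\lie m$ and $\lie l\cap\lie p\subset\lie l_0$.

\begin{lem}\label{lem:smooth}
The map $(A,\xi)\mapsto e^{\ad A}\xi$ is a diffeomorphism from a neighborhood of $(0,\xi_0)$ in $\lie m\times\lie t$ onto a neighborhood of $\xi_0$ in $Z\cap\lie g$.
\end{lem}

\begin{proof}
On $\lie m\times\lie l$ this map is a local diffeomorphism into $\lie g$. So it suffices to show that every $\eta\in Z\cap\lie l$ near $\xi_0$ lies in $\lie t$. Its semisimple part is $L^\C$--conjugate to a point of $\mathcal S$ near $\xi_0$, and thus lies in $\lie t^\C$. Its nilpotent part vanishes because all orbits in $Z$ have dimension at most $\dim G/L$.
\end{proof}

By compactness it is enough to prove Theorem~\ref{thm:main} near one direction. \emph{From now on we fix a generic unit vector $\xi_0\in\lie t_K$ and a small closed ball $U\subset\lie t$ around it, and we write $\lambda=N\xi$ with $\xi\in U$, $|\xi|=1$ and $N$ large.} The positive constants $c,C$ may change from line to line. They and all $O$--terms depend only on $X$ and $U$.

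\section{Elliptic orbits and vectors of low energy}

In this section we express the multiplicity of $\pi_\lambda$ as a number of small eigenvalues.

\subsection{The representations $\pi_\lambda$}

Let $\lie u\subset\lie g^\C$ be the sum of the $\lie t_K$--weight spaces whose weights are positive on $\xi$, and choose positive roots of $\lie k$ compatible with $\lie u$. Let $\rho_c$ and $\rho_n$ be the half sums of the weights of $\lie u_c:=\lie u\cap\lie k^\C$ and $\lie u_n:=\lie u\cap\lie p^\C$. We set
\[
\rho_{\lie u}:=\rho_c+\rho_n,\qquad\delta:=\rho_n-\rho_c,\qquad\Lambda:=\lambda+\delta .
\]
We call $\lambda$ \emph{admissible} if $\Lambda$ is an integral weight of $K$. Then $\Lambda$ defines a character $e^\Lambda$ of $K_L$, and $\lambda-\rho_{\lie u}=\Lambda-2\rho_n$ defines a unitary character of $L$. Let $\pi_\lambda$ be the representation with Harish-Chandra module $A_{\lie l^\C+\lie u}(\lambda-\rho_{\lie u})$. For large $N$ we have the following characterization.

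\begin{thm}[{\cite[Theorem~5.3, Proposition~6.1]{VZ}, \cite{Vo2}}]\label{thm:VZ}
The representation $\pi_\lambda$ is the unique irreducible unitary representation with infinitesimal character $\lambda+\rho_\lambda$ which contains the $K$--type of highest weight $\Lambda$. This $K$--type occurs once.
\end{thm}

\subsection{The energy}

Let $\lie n:=\lie u_c\oplus\overline{\lie u_n}$, so that $\lie m^\C=\lie n\oplus\overline{\lie n}$. Choose an orthonormal basis $(B_j)$ of $\lie n$ in which $B_j$ is either a vector of weight $\alpha_j$ in $\lie u_c$ or a vector of weight $-\alpha_j$ in $\overline{\lie u_n}$. In both cases $[B_j,\overline{B_j}]=i\alpha_j$. A smooth vector $v$ of weight $\Lambda'$ in a unitary representation $\mathcal H$ therefore satisfies
\begin{equation}\label{eq:comm}
\norm{\overline{B_j}v}^2=\norm{B_jv}^2+\ip{\Lambda',\alpha_j}\norm v^2 .
\end{equation}

Let $\mathcal H_\Lambda$ be the subspace on which $K_L$ acts by $e^\Lambda$. The \emph{energy} of a smooth vector $v\in\mathcal H_\Lambda$ is
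\[
\E(v):=2\sum_j\norm{B_jv}^2+\sum_{A\in\lie l\cap\lie p}\norm{Av}^2 .
\]
Here and below a sum over a subspace means a sum over an orthonormal basis. By \eqref{eq:comm},
\begin{equation}\label{eq:shift}
\sum_{A\in\lie g}\norm{(A-i\ip{\lambda,A})v}^2=\E(v)+\bigl(2\ip{\Lambda,\rho_{\lie u}}+|\delta|^2\bigr)\norm v^2\le\E(v)+CN\norm v^2 .
\end{equation}
Thus, up to an additive constant, $\E$ is the quantization of $|\mu-\lambda|^2$.

Let $\Omega_K=-\sum_{A\in\lie k}A^2$ and $\Omega=\Omega_K+\sum_{A\in\lie p}A^2$ be the Casimir elements, and let $\kappa(\Lambda')$ be the value of $\Omega_K$ on the $K$--type $\Lambda'$. By \eqref{eq:comm}, the contributions of $\lie k$ and $\lie p$ to $\E$ are the quadratic forms on $\mathcal H_\Lambda$ of the non-negative operators
\begin{equation}\label{eq:parts}
\Omega_K-\kappa(\Lambda)\qquad\text{and}\qquad\Omega_K-\Omega-2\ip{\Lambda,\rho_n}.
\end{equation}
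The same computation for a highest weight vector shows that every $K$--type $\Lambda'$ of an irreducible unitary representation satisfies
\begin{equation}\label{eq:dirac}
\kappa(\Lambda')-\Omega-2\ip{\Lambda',\rho_n}\ge0 .
\end{equation}

\begin{lem}\label{lem:rigid}
There is $\varepsilon_0>0$ such that the following holds for large $N$. If a representation $\pi$ in the support of $L^2(X)$ contains a vector $v\in\mathcal H_\Lambda$ with $\E(v)<\varepsilon_0N\norm v^2$, then $\pi\cong\pi_\lambda$. In $\pi_\lambda$ the energy has a simple eigenvalue of size $O(1)$, and all other eigenvalues are at least $\varepsilon_0N$.
\end{lem}

\begin{proof}
We proceed in three steps.

\emph{Step 1: the $K$--types.} By \eqref{eq:parts} the energy is a scalar on the intersection of $\mathcal H_\Lambda$ with each $K$--isotypic component. If the $K$--type $\Lambda'$ meets $\mathcal H_\Lambda$, then $\Lambda'-\Lambda$ is a sum of positive roots. If $\Lambda'\ne\Lambda$, one of these roots lies in $\lie u_c$, because the top $\xi$--eigenspace of a $K$--type is irreducible under $K_L$. Then $\kappa(\Lambda')-\kappa(\Lambda)\ge cN$. For small $\varepsilon_0$ we may therefore assume that $v$ is a unit highest weight vector of weight $\Lambda$. Its energy is
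\[
e=\kappa(\Lambda)-\Omega-2\ip{\Lambda,\rho_n}=|\lambda|^2-|\delta|^2-\Omega .
\]
In $\pi_\lambda$ we have $\Omega=|\lambda|^2-|\rho_{\lie u}|^2$, which proves the last assertion of the lemma.

If $\pi$ contained a $K$--type $\Lambda-\beta$ with $\beta$ a weight of $\lie u_n$, then \eqref{eq:dirac} would give $e\ge2\ip{\Lambda,\beta}-C\ge cN$. For small $\varepsilon_0$ no such $K$--type occurs.

\emph{Step 2: cohomology.} Let $V$ be the Harish-Chandra module of $\pi$ and let $R=\dim\lie u_n$. We claim that the character $e^{\Lambda-2\rho_n}$ of $K_L$ occurs in $H^R(\lie u,V)$. The Hochschild--Serre spectral sequence of the subalgebra $\lie u_c$ starts from the groups $H^a(\lie u_c,V\otimes\bigwedge^b\lie u_n^*)$. Their $K_L$--types are among those of $H^a(\lie u_c,V)\otimes\bigwedge^b\lie u_n^*$.

Suppose that our character occurs for $(a,b)$. By Kostant's theorem there are a $K$--type $\Lambda'$ of $V$, an element $w$ of length $a$ in the Weyl group of $K$, and a sum $\sigma$ of $R-b$ weights of $\lie u_n$, such that
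\[
w(\Lambda'+\rho_{\lie k})=\Lambda-\sigma+\rho_{\lie k}
\]
and $\Lambda-\sigma$ is dominant for $K_L$. For large $N$ the right hand side is dominant for $K$. Hence $a=0$ and $\Lambda'=\Lambda-\sigma$. It follows that the character does not occur in total degree $R+1$, nor, by Step~1, in total degree $R-1$. It does occur, with finite multiplicity, for $(a,b)=(0,R)$. This proves the claim.

The center of the enveloping algebra of $\lie l$ has an eigenvector in this isotypic component, on which $\lie t$ acts by $\lambda-\rho_{\lie u}$. By the Casselman--Osborne theorem (see \cite[\S3.1]{Vo}) the infinitesimal character of $\pi$ has a representative $\chi$ with
\begin{equation}\label{eq:chi}
\chi-\lambda\perp\lie t .
\end{equation}

\emph{Step 3: the infinitesimal character.} The operator $2\Omega_K-\Omega=-\sum_{A\in\lie g}A^2$ is $O(N^2)$ on the $K$--types at bounded distance from $\Lambda$. Therefore $\norm{A_1\cdots A_kv}=O(N^k)$ for fixed $A_1,\dots,A_k\in\lie g$. Using \eqref{eq:shift} we obtain by induction
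\[
(A_1\cdots A_kv,v)=\prod_j i\ip{\lambda,A_j}+O(N^{k-1/2}).
\]
We apply this to central elements of the enveloping algebra of $\lie g$. It gives $p(\chi/N)=p(\xi)+O(N^{-1/2})$ for homogeneous generators $p$ of the $W$--invariant polynomials. Hence $\chi/N=w\xi+o(1)$ for some $w\in W$. By \eqref{eq:chi} we have $\ip{w\xi,\xi}=1+o(1)$, so $\chi/N=\xi+o(1)$.

By Theorem~\ref{thm:HO}(1), $\chi\in w'(\lie s+\rho_{\lie s})$ for some $w'\in W$. Since $U$ has positive distance from all translates of $\lie s$ other than $\lie t^\C$, we get $w'\lie s=\lie t^\C$. Then $w'\rho_{\lie s}$ is a half sum of positive roots of $\lie l$ and is orthogonal to $\lie t$. Now \eqref{eq:chi} yields $\chi=\lambda+w'\rho_{\lie s}$, and Theorem~\ref{thm:VZ} shows that $\pi\cong\pi_\lambda$.
\end{proof}

Let $n_X(a)$ be the supremum of the dimensions of the subspaces of $\mathcal C_c^\infty(X)\cap L^2(X)_\Lambda$ on which $\E(f)<a\norm f^2$ for all $f\neq0$.

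\begin{prop}\label{prop:count}
Let $0<\varepsilon\le\varepsilon_0$. For large $N$ we have $\dim\Hom_G(\pi_\lambda,L^2(X))=n_X(\varepsilon N)$.
\end{prop}

\begin{proof}
The space $\mathcal C_c^\infty(X)$ is a dense $G$--invariant space of smooth vectors, hence a core for $-\sum_{A\in\lie g}A^2$. By the min-max principle $n_X(\varepsilon N)$ is the dimension of the spectral subspace of the energy for $[0,\varepsilon N)$. We compute this subspace in the direct integral decomposition of $L^2(X)$. By Lemma~\ref{lem:rigid} each copy of $\pi_\lambda$ contributes a line, and no other representation contributes.
\end{proof}

\section{The generic fibers of the moment map}

We identify $\mu^{-1}(\lambda)$ with the closed $L$--stable set
\[
Y=Y_\xi:=\{x\in X;\ \xi\in\lie h_x^\perp\}.
\]
In this section we describe its geometry, define $Q(X_\lambda)$, and express this number too as a number of small eigenvalues.

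\subsection{Uniform transversality}

\begin{prop}\label{prop:fiber}
The following hold uniformly in $\xi\in U$.
\begin{enumerate}
\item We have $\lie h_y\cap\lie l=\lie l_0$ for all $y\in Y$.
\item The set $Y$ is a uniformly smooth submanifold, and $T_yY=\{A_X(y);\ \ip{\xi,[A,\lie h_y]}=0\}$.
\item If $d(x):=\dist(\xi,\lie h_x^\perp)<c$, then $x=\exp(A)y$ with $y\in Y$ and $|A|\le Cd(x)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal P$ be the compact set of pairs $(\xi,\lie h')\in U\times\mathcal X$ with $\xi\in\lie h'^\perp$. For such a pair the linear space $\lie h'^\perp$ lies in $Z\cap\lie g$. By Lemma~\ref{lem:smooth} it then lies in the tangent space $\lie m\oplus\lie t=\lie l_0^\perp$, so $\lie l_0\subset\lie h'$. Moreover $\lie t\cap\lie h'$ is orthogonal to $\xi$, and hence vanishes because $\xi$ is generic. Thus $\lie h'\cap\lie l=\lie l_0$, which contains (1).

Equivalently, $\lie m+\lie h'^\perp=\lie l_0^\perp$. This says that $\Ad(G)\xi$ and $\lie h'^\perp$ are transversal at $\xi$ inside the manifold $Z\cap\lie g$. In the chart at $y$ the set $Y$ is given by $e^{-\ad A}\xi\in\lie h_y^\perp$, and $[\lie h_y,\xi]\subset\lie h_y^\perp$. So (2) follows from the implicit function theorem, with uniform bounds since $\mathcal P$ is compact.

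Let $\Psi$ be the $\lie t$--coordinate of Lemma~\ref{lem:smooth}. Transversality means that $\Psi|_{\lie h'^\perp}$ is a submersion at $\xi$. If $d(x)$ is small, then $(\xi,\lie h_x)$ is close to $\mathcal P$, so $\Psi|_{\lie h_x^\perp}$ is uniformly submersive near $\xi$. At the point of $\lie h_x^\perp$ closest to $\xi$ its value is $\xi+O(d(x))$. It therefore takes the value $\xi$ at a point $e^{\ad A}\xi\in\lie h_x^\perp$ with $|A|=O(d(x))$. Then $\exp(-A)x\in Y$.
\end{proof}

By (1), $L$ acts on $Y$ through a torus $S$ with Lie algebra $\lie t$. This torus is a quotient of $K_L$ and acts locally freely. Hence $X_\lambda=Y/S$ is an orbifold. It has finitely many components because $\Ad(G)\lambda\cap\lie h^\perp$ is semialgebraic.

\subsection{The Riemann--Roch number}

The form $\omega(A,B):=-\ip{\xi,[A,B]}$ on $\lie g$ has kernel $\lie l$. Let $J$ be the complex structure on $\lie m$ with $\lie n=\{A+iJA;\ A\in\lie m\}$. It is $K_L$--invariant and preserves $\omega$, and $g_J:=\omega(\cdot,J\cdot)$ is positive definite.

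For $y\in Y$ the projection $I_y$ of $\lie h_y$ to $\lie m$ is isotropic. Put $V_y:=JI_y$, and let $E_y$ be the $g_J$--orthogonal complement of $I_y\oplus V_y$. By Proposition~\ref{prop:fiber} we have uniformly smooth $K_L$--equivariant decompositions
\begin{equation}\label{eq:split}
\lie m=I_y\oplus V_y\oplus E_y,\qquad\lie g=\lie h_y\oplus\lie t\oplus E_y\oplus V_y,\qquad T_yY\cong\lie t\oplus E_y .
\end{equation}
We give $Y$ the metric defined by $|\cdot|$ on $\lie t$ and by $g_J$ on $E$. It is $S$--invariant, complete and of bounded geometry.

\begin{lem}\label{lem:delta}
If $Y\neq\emptyset$, then $\delta\in\lie t$. Hence $e^\Lambda$ is a character of $S$.
\end{lem}

\begin{proof}
An element $A\in\lie l_0\cap\lie t_K$ acts trivially on $Y$, hence on $E_y$, and it acts skew-symmetrically on $I_y$. So its trace $-2i\ip{\delta,A}$ on $\lie n\cong I_y^\C\oplus E_y$ vanishes.
\end{proof}

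Let $\vartheta$ be the $\lie t$--valued connection form on $Y$ with kernel $E$. Whenever $B_X(y)$ is tangent to $Y$ we have $\ip{\xi,\vartheta(B_X(y))}=\ip{\xi,B}$. The bracket of the vector fields defined by two sections $A,B$ of $E$ is defined by an element of $-[A,B]+\lie m$. Hence $-\ip{\xi,d\vartheta}=\omega$ on $E$. Up to the factor $N$ this is the reduced symplectic form of $X_\lambda$, and $J$ is a compatible almost complex structure.

The functions $\varphi$ on $Y$ with $\varphi(k^{-1}y)=e^\Lambda(k)\varphi(y)$ for $k\in K_L$ are the sections of an orbifold line bundle $\mathcal L$ on $X_\lambda$. The connection $\nabla=d+i\ip{\Lambda,\vartheta}$ has curvature $-iN\omega+O(1)$. We call a component $Y'$ of $Y$ \emph{integral} if $e^\Lambda$ is trivial on the kernel of the $S$--action on $Y'$. On the other components all sections of $\mathcal L$ vanish.

\begin{defn}\label{def:Q}
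The number $Q(X_\lambda)$ is a sum over the integral components of $Y$. A compact component contributes the index of $\bar\partial+\bar\partial^*$ from even to odd $(0,*)$--forms with values in $\mathcal L$. A non-compact component contributes $\infty$.
\end{defn}

The index is given by Kawasaki's Riemann--Roch formula (\cite{Ka}). An integral component which is a single orbit contributes $1$.

\subsection{Almost holomorphic sections}

Let $n_Y(a)$ be the supremum of the dimensions of the spaces of smooth compactly supported sections of $\mathcal L$ on which $\norm{\bar\partial\varphi}^2<a\norm\varphi^2$ for all $\varphi\ne0$.

\begin{prop}\label{prop:landau}
For large $N$ and $C\sqrt N\le a\le N/2$ we have $n_Y(a)=Q(X_\lambda)$. Every integral component contributes at least $1$.
\end{prop}

\begin{proof}
Both sides are additive, so we may assume that $Y$ is connected and integral.

Suppose first that $Y$ is compact. Put $D=\bar\partial+\bar\partial^*$, and extend $\nabla$ to forms $s=\sum_q s_q$ by a uniformly smooth Hermitian connection which preserves the degree $q$. With $m=\dim_\C E_y$, the Bochner--Kodaira identities read
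\begin{align*}
\norm{Ds}^2&=\norm{\nabla^{0,1}s}^2+N\sum_q q\norm{s_q}^2+O\bigl(\norm s\norm{\nabla s}+\norm s^2\bigr),\\
\norm{\nabla^{1,0}s}^2&=\norm{\nabla^{0,1}s}^2+mN\norm s^2+O\bigl(\norm s\norm{\nabla s}+\norm s^2\bigr).
\end{align*}
The error terms involve only the local geometry, so they are uniform. We conclude that
\begin{equation}\label{eq:BK}
\norm{Ds}^2\ge\tfrac12\norm{\nabla^{0,1}s}^2+N\norm{s-s_0}^2-C\sqrt N\norm s^2 .
\end{equation}
Thus $D^2\ge N/2$ on odd forms. Consequently the index equals $\dim\ker D$, and all non-zero eigenvalues of $D^2$ are at least $N/2$. Since $D\varphi=\bar\partial\varphi$ for sections, we get $n_Y(N/2)\le\dim\ker D$. Conversely, \eqref{eq:BK} shows that every $s\in\ker D$ satisfies $\norm{s_0}\ge\frac12\norm s$ and $\norm{\bar\partial s_0}^2\le C\sqrt N\norm s^2$. This gives the opposite inequality.

Now let $Y$ be arbitrary. We claim that each unit ball of $Y$ contains the center of a disc of fixed radius, transversal to the $S$--orbits, which embeds into $Y/S$ and whose points are fixed only by the kernel of the action.

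By Lemma~\ref{lem:small} and \eqref{eq:split} there is $r_1>0$ such that $\dist(\exp(\tau)y,y)\ge c|\tau|$ for all $\tau\in\lie t$ with $|\tau|\le r_1$. By the pigeonhole principle there is an integer $q_0$ such that every $t\in S$ has a power $t^k=\exp(\tau)$ with $1\le k\le q_0$ and $|\tau|\le r_1$. Suppose that $t$ moves $y$ by at most a small number $r$. Then $|\tau|=O(r)$. The element $t'=t\exp(-\tau/k)$ has order at most $q_0$ and moves $y$ by $O(r)$. So it fixes a point at distance $O(r)$ from $y$, namely the center of mass of the orbit of $y$ under the powers of $t'$.

There are finitely many elements of order at most $q_0$. If such an element acts non-trivially, its fixed point set in a small convex ball is empty or a connected proper totally geodesic submanifold. Hence, for a small fixed $r$, each unit ball contains a point $y$ so far from all these sets that $t'$ must act trivially. Modulo the kernel, only elements $\exp(\tau)$ with $|\tau|=O(r)$ then move $y$ by at most $r$. This proves the claim.

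On such a disc we use normal coordinates $z$ and the radial gauge, in which
\[
\nabla=d-\tfrac{i}{2}N\omega(z,dz)+O(N|z|^2+1).
\]
The section $e^{-N|z|^2/4}$, multiplied by a fixed cutoff function, then satisfies $\norm{\bar\partial\varphi}^2\le C\norm\varphi^2$. So $n_Y(a)\ge1$. If $Y$ is not compact, we find infinitely many such sections with disjoint supports, and $n_Y(a)=\infty$.
\end{proof}

The argument also shows that every element of $S$ with a fixed point in $Y$ has order at most $q_0$. So all components of $Y$ are integral if $e^\Lambda$ is the $q_0!$--th power of a character of $S$.

\section{Proof of the main theorem}

In view of Propositions~\ref{prop:count} and~\ref{prop:landau} it remains to compare $n_X$ with $n_Y$. We first compute the energy near $Y$ and then separate the variables.

\subsection{The energy near the fiber}

Let $V\to Y$ be the bundle with fibers $V_y$. It carries the metric $g_J$ and the metric connection induced from $Y\times\lie m$. By \eqref{eq:split} and Lemma~\ref{lem:small}, the map $\Phi(y,v):=\exp(v)y$ is a $K_L$--equivariant diffeomorphism from a tube of fixed radius onto a neighborhood of $Y$.

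The invariant measure pulls back to $\varrho\,dy\,dv$, where $\varrho$ is $K_L$--invariant and has bounded logarithmic derivatives. For a smooth function $f\in L^2(X)_\Lambda$ supported in the tube we put $\tilde f:=\varrho^{1/2}f\circ\Phi$, so that $\norm{\tilde f}=\norm f$. For $A\in\lie m\oplus\lie l_0$ let $\nabla_A$ be the horizontal derivative along the $E_y$--component of $A$ plus the vertical derivative along its $V_y$--component.

\begin{lem}\label{lem:field}
For $A\in\lie m\oplus\lie l_0$ with $|A|\le1$ we have at the point $(y,v)$
\[
\widetilde{A_Xf}=\nabla_A\tilde f-iN\omega(v,A)\tilde f+O\Bigl(|v|\bigl(|\nabla\tilde f|+N|v||\tilde f|\bigr)+|\tilde f|\Bigr).
\]
\end{lem}

\begin{proof}
We decompose $\Phi^*A_X$ at $(y,v)$ into the vector generated by some $\tau\in\lie t$, the horizontal lift of some $w\in E_y$, and a vertical vector. By \eqref{eq:split} the last two give $\nabla_A\tilde f+O(|v||\nabla\tilde f|)$. By equivariance the first gives $-i\ip{\Lambda,\tau}\tilde f$. Both $\delta$ and the factor $\varrho^{1/2}$ contribute $O(|\tilde f|)$. It remains to compute $\ip{\xi,\tau}$.

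Let $(y_s,v_s)$ be a curve with our tangent vector. Then $\dot y=(\tau+w)_X(y)$, and $\dot v\in\lie m$ lies in $V_y$ up to $O(|v|)$. Differentiating $\exp(v_s)y_s$ yields
\[
e^{-\ad v}A\equiv\dot v-\tfrac12[v,\dot v]+\tau+w+O(|v|^2)\pmod{\lie h_y}.
\]
We pair this with $\xi$, which is orthogonal to $\lie h_y$, $\lie m$ and $\lie l_0$. Since $V_y$ is isotropic, we obtain $\omega(v,A)=\ip{\xi,\tau}+O(|v|^2)$.
\end{proof}

Let $(v_j)$ be an orthonormal basis of $V_y$ with coordinates $v^j$, and let $(e_k)$ be a unitary basis of $E_y$. The vectors $v_j+iJv_j$ and $e_k+iJe_k$ form a basis of $\lie n$. Up to the error term of Lemma~\ref{lem:field}, they act as $\partial_j+Nv^j$ and as the components of the horizontal operator $\bar\partial$, respectively, while $\lie l\cap\lie p$ acts as zero. We therefore define
\[
\E_0(\tilde f):=\sum_j\norm{(\partial_j+Nv^j)\tilde f}^2+\norm{\bar\partial\tilde f}^2 .
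\]

\begin{lem}\label{lem:compare}
If $f$ has compact support in the tube $|v|\le N^{-1/4}$, then
\[
\E_0(\tilde f)\le C\bigl(\E(f)+\sqrt N\norm f^2\bigr)\qquad\text{and}\qquad\E(f)\le C\bigl(\E_0(\tilde f)+\sqrt N\norm f^2\bigr).
\]
\end{lem}

\begin{proof}
We apply Lemma~\ref{lem:field} to a basis of $\lie m$ and absorb the error term. Together with \eqref{eq:shift} this gives
\[
\norm{\nabla\tilde f}^2+N^2\norm{\,|v|\tilde f}^2\le C\bigl(\E(f)+N\norm f^2\bigr).
\]
The squared $L^2$--norm of the error term is thus at most $C(N^{-1/2}\E(f)+\sqrt N\norm f^2)$. The passage from $(B_j)$ to the above basis of $\lie n$ is uniformly bounded in both directions. Both inequalities follow for large $N$.
\end{proof}

\subsection{Separation of variables}

In each fiber of $V$ the first term of $\E_0$ is a harmonic oscillator. Its kernel is spanned by the normalized Gaussian $\gamma$ proportional to $e^{-N|v|^2/2}$, and its other eigenvalues are at least $2N$. Write $\tilde f=\varphi\gamma+f'$ with $f'$ fiberwise orthogonal to $\gamma$. Since $\gamma$ is $K_L$--invariant, $\varphi$ is a section of $\mathcal L$. Since parallel transport is orthogonal, $\bar\partial$ respects the decomposition. Hence
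\begin{equation}\label{eq:separate}
\E_0(\tilde f)\ge\norm{\bar\partial\varphi}^2+2N\norm{f'}^2 .
\end{equation}
Let $\psi$ be a cutoff function of $|v|$ which equals $1$ for $|v|\le\frac12N^{-1/4}$, vanishes for $|v|\ge N^{-1/4}$, and has derivative $O(N^{1/4})$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a small $\varepsilon\in(0,\varepsilon_0]$. By Proposition~\ref{prop:count} we must show that $n_X(\varepsilon N)=Q(X_\lambda)$ for large $N$.

For a compactly supported section $\varphi$ of $\mathcal L$ define $f$ by $\tilde f=\psi\varphi\gamma$. Then $\norm f\ge\frac12\norm\varphi$, and Lemma~\ref{lem:compare} gives
\[
\E(f)\le C\bigl(\norm{\bar\partial\varphi}^2+\sqrt N\norm\varphi^2\bigr).
\]
By Proposition~\ref{prop:landau} it follows that $Q(X_\lambda)=n_Y(C\sqrt N)\le n_X(\varepsilon N)$.

Conversely, let $f\in\mathcal C^\infty_c(X)\cap L^2(X)_\Lambda$ satisfy $\E(f)\le\varepsilon N\norm f^2$. The integrand on the left hand side of \eqref{eq:shift} does not depend on the orthonormal basis. At a point $x$ we choose a basis which contains a basis of $\lie h_x$. The corresponding vector fields vanish at $x$, so the integrand is at least $N^2d(x)^2|f(x)|^2$. This shows
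\[
\int_Xd(x)^2|f(x)|^2\,dx\le CN^{-1}\norm f^2 .
\]
By Proposition~\ref{prop:fiber}(3) we have $d(x)\ge cN^{-1/4}$ wherever $\psi\ne1$. Hence $\norm{f-\psi f}^2\le CN^{-1/2}\norm f^2$. If $Y$ is empty, this forces $f=0$, as required.

Otherwise write $\widetilde{\psi f}=\varphi\gamma+f'$. We have $\E(\psi f)\le2\E(f)+C\sqrt N\norm f^2$. So Lemma~\ref{lem:compare} and \eqref{eq:separate} give
\[
\norm{\bar\partial\varphi}^2+2N\norm{f'}^2\le C\bigl(\varepsilon N+\sqrt N\bigr)\norm f^2,
\]
where $C$ does not depend on $\varepsilon$. For small $\varepsilon$ and large $N$ we conclude that $\norm\varphi\ge\frac12\norm f$ and $\norm{\bar\partial\varphi}^2\le\frac14N\norm\varphi^2$. Since $f\mapsto\varphi$ is linear, this proves $n_X(\varepsilon N)\le n_Y(N/2)=Q(X_\lambda)$.
\end{proof}

\section{Applications}

\subsection{Real spherical spaces}

We use two results on real spherical spaces. Every irreducible representation has finite multiplicity in $\mathcal C^\infty(X)$ (\cite[Theorem~A]{KO}). The infinitesimal characters of the discrete series are real and lie in a lattice (\cite[Theorem~1.1]{KKOS}).

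\begin{proof}[Proof of Theorem~\ref{thm:spherical}]
(1) Suppose that $Y_{\xi_0}$ is not compact. By Proposition~\ref{prop:fiber}(3) the same holds for $Y_\xi$ with $\xi$ near $\xi_0$. Choose a large character $e^\Lambda$ of $S$ which is a $q_0!$--th power and whose direction is close to $\xi_0$. By Lemma~\ref{lem:delta} the element $\lambda=\Lambda-\delta$ lies in $\lie t$. It is admissible and all components of $Y$ are integral. By Theorem~\ref{thm:main} the multiplicity of $\pi_\lambda$ is infinite, which contradicts \cite{KO}.

(2) Let $\pi$ belong to the discrete series and have infinitesimal character $\lambda+\rho_\lambda$. Every representative in $\lie s+\rho_{\lie s}$ is at bounded distance from some $w\lambda\in\Gamma$. For large $\lambda$ genericity implies that $w\lambda\in\lie s$ and that the roots outside $\lie l_{\lie s}$ are large on $w\lambda$. So Theorem~\ref{thm:HO}(2) attaches $\pi$ to a semisimple orbit $\Ad(G)\lambda'$. As the infinitesimal character is real, $\lambda'$ is elliptic. We may thus take $\lambda'\in\lie t_K$, and $\pi=\pi_{\lambda'}$.

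Now $\lambda'+\rho_{\lambda'}=w(\lambda+\rho_\lambda)$ for some $w\in W$. The roots which vanish on $\lambda'$ are bounded on $w\lambda$, and therefore vanish on it. The two centralizers have the same dimension, so they coincide. Projecting to their center gives $\lambda'=w\lambda$. The multiplicities are given by Theorem~\ref{thm:main}.

(3) By \eqref{eq:split} a non-empty $X_\lambda$ has dimension $2\dim X-\dim_\C Z-\dim_\C\lie s$. This number is twice the minimal codimension of a Borel orbit in $G^\C/H^\C$ (\cite[Satz~7.1]{Kn1}), hence zero. Each component of $Y$ is then a single orbit, and the claim follows from Definition~\ref{def:Q}.
\end{proof}

By Theorem~\ref{thm:HO}(1) and \cite{KKOS}, every discrete series representation has a parameter $\lambda\in\mathcal S$ which lies in a lattice. The cones $\Gamma$ exhaust the complement of finitely many proper subspaces. So the lattice points not covered by Theorem~\ref{thm:spherical} have density zero.

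\begin{ex}
Let $X$ be symmetric, with $H$ stable under $\theta$. An elliptic orbit meets $\lie h^\perp$ in at most one $H$--orbit, and we may then take $\lie t\subset\lie k\cap\lie h^\perp$. This orbit is integral exactly when the $K$--type $\Lambda$ has a $(K\cap H)$--fixed vector. We recover the representations of Flensted-Jensen (\cite{FJ}), each with multiplicity one.
\end{ex}

\subsection{Separation of orbits and multiplicity one}

Let $X$ again be arbitrary. A \emph{chamber} is a connected component of the set of generic elements of $\lie t_K$. The following statement is a version of Brion's theorem for the discrete series.

\begin{cor}
Let $\xi$ lie in a chamber $\mathcal C$ and suppose $X_\xi\neq\emptyset$. Let $\Gamma\subset\mathcal C\cup\{0\}$ be a closed cone with non-empty interior in $\mathcal C$. The multiplicities of $\pi_\lambda$ in $L^2(X)$, for large admissible $\lambda\in\Gamma$, are
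\begin{enumerate}
\item all finite if and only if $X_\xi$ is compact, and they are then given by a quasi-polynomial in $\lambda$;
\item bounded if and only if $X_\xi$ is finite, i.\,e.\ $\mu$ almost separates the $G$--orbits over $\mathcal C$;
\item at most one if and only if $X_\xi$ is a point, i.\,e.\ $\mu$ separates the $G$--orbits over $\mathcal C$.
\end{enumerate}
\end{cor}

\begin{proof}
By Proposition~\ref{prop:fiber}(3), non-emptiness and compactness of $Y_\xi$ are locally constant on $\mathcal C$. In the compact case the $Y_\xi$ are the fibers of a proper $S$--invariant submersion. They are therefore equivariantly diffeomorphic, with homotopic almost complex structures, and Kawasaki's formula is quasi-polynomial in $\Lambda$. This proves the sufficiency in each case.

For the converse we let $e^\Lambda$ run through $q_0!$--th powers. By Proposition~\ref{prop:landau} each component then contributes at least $1$, and a non-compact one contributes $\infty$. If $\dim X_\xi>0$, the Gaussian sections in the proof of that proposition can be placed on any given number of disjoint discs, so the multiplicities are unbounded.
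\end{proof}

\subsection{Restrictions of discrete series}

Let $G'\subset G$ be a connected $\theta$--stable algebraic subgroup such that $\lie g'$ contains no non-zero ideal of $\lie g$. Suppose that both groups have compact Cartan subgroups, and let $p\colon\lie g\to\lie g'$ be the orthogonal projection. If $p$ is proper on $\Ad(G)\lambda$, then the restriction of the discrete series $\pi_\lambda$ to $G'$ is admissible, and Paradan (\cite{Pa}) has computed it for all parameters. Without properness the restriction may have continuous spectrum and infinite multiplicities. Its generic discrete part is nevertheless given by reduced spaces.

\begin{cor}
There are finitely many hyperplanes in $\lie t_K\times\lie t_{K'}$ with the following property. In every closed cone which meets them only in $0$, all but finitely many pairs $(\lambda,\nu)$ of Harish-Chandra parameters satisfy
\[
\dim\Hom_{G'}(\pi'_\nu,\pi_\lambda)=Q\Bigl(\bigl\{\eta\in\Ad(G)\lambda;\ p(\eta)\in\Ad(G')\nu\bigr\}/G'\Bigr).
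\]
\end{cor}

\begin{proof}
We apply Theorem~\ref{thm:main} to $X=(G\times G')/G'$ and the parameter $(\lambda,-\nu)$. Since $L^2(X)=L^2(G)$, the left hand side is the multiplicity of $\pi_\lambda\otimes\pi'_{-\nu}$. The space on the right is $X_{(\lambda,-\nu)}$.

It remains to see that $\lie s$ is a full Cartan subalgebra, i.\,e.\ that $\mu$ is submersive somewhere. This holds if $\lie g'\cap\lie g_\eta=0$ for some $\eta\in\lie g$. Otherwise all the rational subspaces $\lie t_K^\C\cap\Ad(g)\lie g'^\C$, $g\in G^\C$, are non-zero. There are only countably many of them, so one is contained in $\Ad(g)\lie g'^\C$ for all $g$. Then $\lie g'$ contains a non-zero ideal of $\lie g$, contrary to our assumption.
\end{proof}

\end{document}
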